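\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Limits of Hitchin's hyperk\"ahler metric at nodal curves}
\author{Claude}
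\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute pointed Gromov--Hausdorff limits of Hitchin's hyperk\"ahler metric, without rescaling, as the Riemann surface degenerates to an arbitrary stable curve. The rank is arbitrary and the degree is coprime to it. The limit is the product of a completed moduli space of tame harmonic bundles on the normalization with one flat orbifold for each node. This orbifold is the quotient of three copies of a real Cartan subspace by the Weyl group of a root subsystem.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed Riemann surface of genus at least two. The moduli space $M(X)$ of stable trace-free Higgs bundles of rank $n$, with fixed determinant of degree coprime to $n$, carries a complete hyperk\"ahler metric \cite{H,S2}. In one of its complex structures, $M(X)$ is a character variety and does not depend on the conformal structure of $X$. The metric does depend on it, and this raises the problem of finding its limit when $X$ approaches the boundary of the Deligne--Mumford moduli space.

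Several related questions have been answered. Balaji--Barik--Nagaraj \cite{BBN} constructed an algebraic degeneration of the moduli space. Wolf \cite{Wo} studied harmonic maps on degenerating hyperbolic surfaces. In the work closest to ours, Swoboda \cite{Sw} showed in rank two that suitable singular solutions of Hitchin's equations on a nodal curve are limits of smooth solutions. Hyperk\"ahler metrics on moduli spaces over punctured curves were constructed by Konno \cite{K}, Nakajima \cite{N} and Biquard--Boalch \cite{BB}. In physics, the degeneration is a weak coupling limit in which a vector multiplet decouples at each node \cite{GMN}. To our knowledge, however, the limit of the metrics on the moduli spaces has not been determined, even in rank two. The analogous question for Nahm's equations on a graph with a long edge was recently raised by Maiza \cite{M}.

In this paper, we find the limit for every stable curve and every rank. We allow the necks to grow at unrelated rates. The answer depends on the base points, which we take to have bounded Higgs fields and to satisfy two non-degeneracy conditions (Definition \ref{def:adm}). These conditions hold automatically when the limiting eigenvalues of the monodromies around the necks are generic. In that case, the limit is the complete manifold
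\[
N\times\R^{3(n-1)\cdot\#\{\text{nodes}\}},
\]
where $N$ is a moduli space of tame harmonic bundles on the normalization, with its $L^2$ metric. A torus of dimension $n-1$ collapses at each node.

We also allow eigenvalues to collide. The local monodromies then acquire Jordan blocks and $N$ has to be completed. Moreover, each Euclidean factor is divided by the Weyl group of a root subsystem, which records the speed of the collisions.

The proof does not use a gluing theorem for Hitchin's equations. The energy of the harmonic metric is a global K\"ahler potential on $M(X)$. Like a Kempf--Ness potential, it is defined by minimization, so it can be bounded from above with test metrics. We compute it up to $o(1)$ in coordinates where the volume form is known. Savin's theorem \cite{Sa} then turns uniform convergence of potentials into smooth convergence of metrics. This way of using Savin's theorem comes from Y.~Li's work on collapsing Calabi--Yau metrics \cite{L}. Finally, the segment inequality \cite{CC} shows that the region missed by our coordinates contributes only a metric completion.

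\subsubsection*{Organization of the paper}
Section \ref{sec:prelim} contains background material and the gluing coordinates, and the results are stated in \S\ref{sec:results}. We compute the energy in \S\ref{sec:energy}. Smooth convergence is proved in \S\ref{sec:smooth} and Gromov--Hausdorff convergence in \S\ref{sec:GH}. Examples are given in \S\ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The symmetric space}

Let $G=\mathrm{SL}(n,\C)$, let $T$ be the diagonal torus, $\ft$ its Lie algebra, and $\fa\subset\ft$ the subspace of real matrices. Matrices have the norm $|s|^2=\tr ss^*$. An element of $\fa$ is {\bf dominant} if its entries are non-increasing. Let $B_+$ and $B_-$ be the upper and lower triangular subgroups, with unipotent radicals $U_\pm$. For $b\in B_\pm$, the logarithms of the moduli of its diagonal entries form an element $\log|b|\in\fa$.

Let $Y=G/\mathrm{SU}(n)$, with origin $o$. We normalize its metric so that $d(o,go)=|\kappa(g)|$, where $\kappa(g)\in\fa$ lists the logarithms of the singular values of $g$ in decreasing order. For either sign, every $y\in Y$ is uniquely $\nu e^po$ with $\nu\in U_\pm$ and $p\in\fa$. In these coordinates the metric is
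\begin{equation}\label{eq:iwasawa}
|dp|^2+\tfrac12|e^{-\ad p}(\nu^{-1}d\nu)|^2 .
\end{equation}
Put $\pi_\pm(y)=p$. Then $\pi_\pm$ is $1$-Lipschitz, and $\pi_\pm(by)=\pi_\pm(y)+\log|b|$ for $b\in B_\pm$.

\subsection{The hyperk\"ahler space $M(X)$}

Fix an integer $d$ coprime to $n$ and a point of $X$. By a {\bf flat bundle} we mean a flat $G$-bundle on the complement of this point, with monodromy $e^{2\pi id/n}$ around it. Its adjoint bundle and its associated $Y$-bundle extend over $X$. A {\bf metric} is a section $u$ of the $Y$-bundle. It splits the flat connection as $D=\nabla+\psi$, with $\nabla$ unitary, $\psi$ self-adjoint and $|\psi|=|du|$.

Every flat bundle on $X$ is irreducible and has a unique {\bf harmonic metric} \cite{C,D}. This metric minimizes $\int_X|du|^2$ and satisfies $\nabla^*\psi=0$. We regard $M(X)$ as the smooth affine variety of flat bundles, and denote the minimal energy by $\E:M(X)\to\R$. We use the following standard facts \cite{H,HKLR,S2}.

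\begin{itemize}
\item[(H1)] The norm of a tangent vector in $H^1(X;\ad)$ is the least $L^2$ norm of a representative. This metric is complete and hyperk\"ahler. Up to a constant, its holomorphic symplectic form is $\Omega(\alpha,\alpha')=\int_X\tr\alpha\wedge\alpha'$.
\item[(H2)] Its K\"ahler form is $i\partial\bar\partial\E$.
\item[(H3)] For every domain $S\subset X$, the function $\|\psi\|_{L^2(S)}$ is $1$-Lipschitz on $M(X)$.
\end{itemize}

The last fact holds because $M(X)$ is a Riemannian quotient of a space of connections on a fixed Hermitian bundle, and $D\mapsto\psi$ is an orthogonal projection.

\subsection{Degenerating curves}

Let $X_j$ converge to a stable curve with set of nodes $I$, and let $\Sigma$ be the complement of the nodes. It consists of a compact core $\Sigma_0$ and, for each $e\in I$, two ends labelled $\pm$ with conformal coordinates $(t,\theta)\in[0,\infty)\times\R/\Z$. Let $\Sigma_\tau$ be the union of $\Sigma_0$ and the regions $t\le\tau$.

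After passing to a subsequence, $X_j$ is obtained from $\Sigma_0$ by attaching necks $[0,l_e]\times\R/\Z$, where $l_e=l_{e,j}\to\infty$. The point $(t,\theta)$ of the $+$ end is identified with the point $(l_e-t,\theta)$ of the $-$ end. The conformal structures on $\Sigma_0$ depend on $j$ and converge smoothly; the twisting angles are absorbed into them. We put the marked point in the interior of $\Sigma_0$ and write $M_j=M(X_j)$. We often omit the indices $e$ and $j$. In that case, a formula is meant for each node separately.

Let $\cX$ be the character variety of flat bundles on $\Sigma$. It is affine, and its coordinate ring is generated by traces \cite{P}. Choose a flat frame on the universal cover of each end. A metric is then given on the ends by maps
\[
u^\pm:[0,\infty)\times\R\to Y,\qquad u^\pm(t,\theta+1)=A^\pm u^\pm(t,\theta),
\]
where $A^\pm=A_e^\pm\in G$ are the {\bf local monodromies}. Recall that a matrix is {\bf regular} if all its eigenspaces are lines. Let $\cN\subset\cX$ be the Zariski-open set of bundles that are irreducible on each component of $\Sigma$ and have regular local monodromies. Define
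\[
Z=\{(x,a)\in\cN\times T^I: A_e^+,\ A_e^-\text{ and }a_e\text{ have the same characteristic polynomial}\},
\]
and let $N(a)\subset\cN$ be the fibre of $Z$ over $a$.

By irreducibility, $H^1(\Sigma;\ad)\to H^1(\partial\Sigma_0;\ad)$ is onto. At a regular element $A$, the differential of the characteristic polynomial identifies $\operatorname{coker}(\Ad_A-1)$ with $\C^{n-1}$ \cite{St}. Hence $Z\to T^I$ is a submersion. The tangent space of $N(a)$ consists of the classes in $H^1(\Sigma;\ad)$ with compactly supported representatives. On it, $\int\tr\alpha\wedge\alpha'$ defines a symplectic form $\Omega_N$ \cite{GHJW}. This form varies holomorphically over $Z$, because $\Ad_{A^\pm}-1$ has constant rank.

Frames on the ends are {\bf adapted} to $(x,a)$ if $A_e^\pm\in B_\pm$ and both have diagonal $a_e$. A regular matrix $A$ has exactly one invariant flag with a given ordering of its eigenvalues, namely the kernels of $\prod_{i\le k}(A-a_i)$. So adapted frames exist, are unique up to $B_\pm$, and can locally be chosen holomorphically. A {\bf chart} of $Z$ consists of local coordinates $z=(\zeta,a)$, a holomorphic family of flat connections $D_z$ on a fixed bundle, and a holomorphic family of adapted frames.

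\subsection{Gluing coordinates}

Suppose that each $a_e$ has distinct entries. There are unique $\nu^\pm\in U_\pm$ with $A^\pm=\nu^\pm a(\nu^\pm)^{-1}$. For $h\in T^I$, let $\Gamma_j(z,h)\in M_j$ be the bundle obtained by gluing the ends with
\begin{equation}\label{eq:glue}
g=\nu^+h(\nu^-)^{-1},\qquad\text{so that}\qquad u^+(t,\theta)=g\,u^-(l-t,\theta).
\end{equation}
Throughout, we write
\[
\lambda=\log|a|,\qquad H=\log|h|.
\]
We call $a$ {\bf separated} if the entries of each $a_e$ differ by at least $1/l_e$. If $a$ is separated and $z$ stays in a compact subset of a chart, then $\nu^\pm$ and their inverses are $O(l^C)$, with an exponent depending only on $n$.

\begin{lemma}\label{lem:glue}\
\begin{itemize}
\item[$(1)$] The map $\Gamma_j$ is a local biholomorphism. For fixed $z$, its fibres are the cosets of a fixed finite subgroup of $T^I$.
\item[$(2)$] The action of $T^I$ on $h$ has moment map $\pm\log a$, and $\Omega$ restricts on a level set of $a$ to the pullback of $\Omega_N$. Hence the top power of $\Gamma_j^*\Omega$ is a constant times the product of the top power of $\Omega_N$ and the invariant holomorphic volume forms in $a$ and $h$.
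\item[$(3)$] A change of adapted frames multiplies $h$ by a ratio of the diagonal parts of the changes. If $a$ is separated and $z$ stays in a compact set, reordering the eigenvalues by a permutation $w$ replaces $H$ by $wH+O(\log l)$.
\end{itemize}
\end{lemma}

\begin{proof}
The matrices \eqref{eq:glue} are all the elements of $G$ intertwining $A^-$ with $A^+$. The automorphisms of $x$ are central on each component of $\Sigma$. So $\Gamma_j$ has the stated fibres and is locally injective. Its source and target both have dimension $-\chi(\Sigma)\dim G$, which proves (1).

Part (2) is Goldman's description of twist flows \cite{G}. The variation $s\in\ft$ of $\log h$ is represented by $\pm s\,d\chi$, where $\chi(t)$ goes from $0$ to $1$ in the neck. Its pairing with any other variation is $\pm\tr(s\,\delta\log a)$. Tangent vectors to $N(a)$ are represented by forms supported in the core, where $\Omega$ and $\Omega_N$ are given by the same integral.

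For (3), a change of frame by $b\in B_+$ with diagonal $b_0$ replaces $g$ by $bg$ and $\nu^+$ by $b\nu^+b_0^{-1}$. So it replaces $h$ by $b_0h$, and the $-$ end is similar. The eigenbases attached to two orderings differ by monomial matrices which, together with their inverses, are $O(l^C)$.
\end{proof}

\subsection{Two results from analysis}

\begin{proposition}\label{prop:savin}
Let $\varphi_j$ be smooth plurisubharmonic functions on a domain in $\C^m$ with $\det(\partial\bar\partial\varphi_j)=|f_j|^2$. Suppose that the $f_j$ are holomorphic and converge locally uniformly to a nowhere vanishing function $f$. If $\varphi_j$ converges locally uniformly to a locally semiconcave function $\varphi$, then $\varphi$ is smooth and strictly plurisubharmonic, and the convergence is smooth.
\end{proposition}

\begin{proof}
The Monge--Amp\`ere operator is continuous under uniform limits \cite{BT}, so $\varphi$ solves $\det(\partial\bar\partial\varphi)=|f|^2$ weakly. It is plurisubharmonic and semiconcave, so $\Delta\varphi$ is locally bounded. A continuous weak solution with bounded Laplacian and smooth positive right-hand side is $C^{2,\alpha}$ \cite{Wa}, and hence smooth.

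Replacing the coordinate $z_1$ locally by $\int f_j\,dz_1$, we may assume that $f_j=f=1$. Savin's theorem \cite{Sa}, in the form used in \cite{L}, now applies. It states that a plurisubharmonic solution of this equation which is sufficiently $C^0$-close to a given smooth solution on a ball is $C^k$-close to it on a smaller ball.
\end{proof}

The second result is the {\bf segment inequality} \cite[Theorem 2.11]{CC}. On a complete $m$-manifold with $\mathrm{Ric}\ge0$, let $S_1,S_2\subset B_R(p)$ and $\phi\ge0$. Let $\gamma_{qq'}$ denote a minimizing geodesic from $q$ to $q'$. Then
\begin{equation}\label{eq:segment}
\int_{S_1\times S_2}\Big(\int_{\gamma_{qq'}}\phi\Big)\,dq\,dq'\le C(m)R\,(\vol S_1+\vol S_2)\int_{B_{2R}(p)}\phi .
\end{equation}

\section{Statement of results}\label{sec:results}

We first describe the metric on $N(a)$. Let $\beta=(\beta_e)\in\fa^I$ be dominant and let $x\in N(a)$. The growth rates of flat sections with respect to the rays $e^{\pm t\beta}o$, in adapted frames, make $x$ a filtered local system. It has degree zero and is stable, being irreducible. By Simpson's theorem \cite{S1}, it has a unique tame harmonic metric with these growth rates. The arguments of $a$ determine the parabolic weights of the corresponding Higgs bundle. The pair $(\lambda,\beta)$ determines the eigenvalues of its residues. Using this harmonic metric, define the {\bf $L^2$ metric} on $N(a)$ by
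\begin{equation}\label{eq:L2}
g_\beta(v,v)=\inf\{\|\alpha\|^2_{L^2(\Sigma)}:\alpha\text{ is a compactly supported representative of }v\}.
\end{equation}

\begin{definition}\label{def:adm}
A sequence $\rho_j\in M_j$ is {\bf admissible} if the following hold.
\begin{itemize}
\item[(A1)] The energy of its harmonic metric is $O(1)$ on $\Sigma_0$ and $O(l_e)$ on each neck.
\item[(A2)] The restrictions $\rho_j|_{\Sigma_0}$ converge in $\cX$ to a point $x\in\cN$.
\item[(A3)] For some $c>0$, the eigenvalues of the monodromy around each neck differ by at least $c\,l_e^{-1/2}$.
\end{itemize}
\end{definition}

Condition (A1) holds when the Higgs fields are uniformly bounded in the cylindrical coordinates. Condition (A3) allows eigenvalues to coincide in the limit.

Write an admissible sequence as $\rho_j=\Gamma_j((x_j,a_j),h_j)$. We will see in \S\ref{sec:coercive} that $H_j=O(l)$. By Lemma \ref{lem:glue}(3), we can order the eigenvalues so that $H_j$ is within $O(\log l)$ of the dominant chamber. Pass to a subsequence along which $a_j\to a$ and $H_j/l\to\beta$, and along which each of the quantities
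\[
l^{1/2}|(a_j)_i-(a_j)_k|,\qquad l^{-1/2}|(H_j)_i-(H_j)_k|\qquad(i\ne k)
\]
either stays bounded or tends to infinity. Let $\Psi'_e$ be the set of roots $(i,k)$ for which the first is bounded, and $\Psi_e$ the set for which both are bounded. These are root subsystems. We denote their Weyl groups by $W_{\Psi_e}$ and $W_{\Psi'_e}$, and call $(x,a,\beta,\Psi)$ the {\bf type} of the subsequence.

\begin{theorem}\label{thm:main}
Let $\rho_j$ be admissible of type $(x,a,\beta,\Psi)$, and let $N$ be the component of $N(a)$ containing $x$. Then $g_\beta$ is a hyperk\"ahler metric on $N$. Along a subsequence, $(M_j,\rho_j)$ converges in the pointed Gromov--Hausdorff sense to the metric product
\[
\overline N\times\prod_{e\in I}(\fa\otimes\R^3)/W_{\Psi_e},
\]
where $\overline N$ is the metric completion of $(N,g_\beta)$.

Conversely, let $(x,a)\in Z$, let $\beta$ be dominant, and let $\Psi_e$ be root subsystems whose Weyl groups fix $a_e$ and $\beta_e$. Then there is an admissible sequence of type $(x,a,\beta,\Psi)$.
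\end{theorem}

The last subsequence only serves to make the base points converge.

Call $a$ {\bf generic} if each $a_e$ has distinct entries and no bundle with these local eigenvalues is reducible on a component of $\Sigma$. We will see in \S\ref{sec:examples} that this holds outside finitely many hypersurfaces of $T^I$.

\begin{corollary}\label{cor:generic}
Suppose that $\rho_j$ satisfies \textup{(A1)} and that the eigenvalues around the necks have a generic limit. Then a subsequence of $(M_j,\rho_j)$ converges to $N\times\R^{3(n-1)|I|}$, and $(N,g_\beta)$ is a complete hyperk\"ahler manifold.
\end{corollary}

Over a dense open part of the limit, the convergence is smooth once the collapsing tori are unwrapped. To state this, we choose centres $\hat a_j\in T^I$ and $\hat\beta_j\in\fa^I$. Obtain $\hat a_j$ from $a_j$ by averaging the logarithms of its entries over clusters of size $O(l^{-1/2})$. Obtain $\hat\beta_j$ from $H_j/l$ by averaging its entries over such clusters. Then $\hat a_j$ is fixed by $W_{\Psi'}$, and $\hat\beta_j$ is fixed by $W_\Psi$ and dominant for large $j$. For a chart of $Z$ around any point of $N$, put
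\begin{equation}\label{eq:chart}
\Theta_j(\zeta,\xi,\eta)=\Gamma_j\big((\zeta,\ \hat a_je^{\xi/\sqrt l}),\ e^{l\hat\beta_j+\sqrt l\,\eta}\big).
\end{equation}
Here $\xi,\eta\in\ft^I$, and $\xi_i\neq\xi_k$ for $(i,k)\in\Psi'$. On each compact set of such $(\zeta,\xi,\eta)$ and for large $j$, the eigenvalues are separated and $\Theta_j$ is a local biholomorphism.

\begin{theorem}\label{thm:smooth}
The pullbacks of Hitchin's metrics by $\Theta_j$ converge smoothly on compact sets to $g_\beta+|d\xi|^2+|d\eta|^2$.
\end{theorem}

These results follow from an asymptotic formula for the energy. It involves a renormalized energy $\E_\beta$ on each chart of $Z$, defined in \S\ref{sec:renorm}.

\begin{theorem}\label{thm:energy}
Let $z_j=(x_j,a_j)\to z$ in a chart of $Z$, with $a_j$ separated. Suppose that $H_j=l\beta_j+O(\sqrt l)$, where the $\beta_j$ are dominant and converge to $\beta$. Then
\[
\E(\Gamma_j(z_j,h_j))=\sum_{e\in I}\Big(l_e|\lambda_{j,e}|^2+\frac{|H_{j,e}|^2}{l_e}\Big)+\E_\beta(z)+o(1).
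\]
Moreover, the harmonic metrics converge smoothly on compact subsets of $\Sigma$ to the tame harmonic metric determined by $z$ and $\beta$.
\end{theorem}

\section{Asymptotics of the energy}\label{sec:energy}

\subsection{Coercivity}\label{sec:coercive}

\begin{lemma}\label{lem:coercive}\
\begin{itemize}
\item[$(1)$] For a flat bundle on $\Sigma$ with a metric $u$, the trace of the monodromy along a fixed loop is bounded in terms of $\|du\|_{L^2(\Sigma_0)}$.
\item[$(2)$] Fix $\tau\ge0$, a compact subset of a chart of $Z$, and a reference metric $u_0$. For every $z$ in this subset and every metric $u$, the $L^2$ norms of $d(u,u_0)$ on $\Sigma_\tau$ and on $\partial\Sigma_\tau$ are at most $C_\tau(1+\|du\|_{L^2(\Sigma_\tau)})$.
\end{itemize}
\end{lemma}

\begin{proof}
Work on one component of $\Sigma_\tau$, and fix a finite generating set $S$ of its fundamental group which contains the given loop. In the universal cover, choose a compact connected domain containing a fundamental domain and its $S$-translates. By the Poincar\'e inequality, there is $y\in Y$ such that $\|d(u,y)\|_{L^2}\le C\|du\|_{L^2}$ on this domain. Equivariance gives
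\[
\delta(y):=\max_{\gamma\in S}d(y,\gamma y)\le C\|du\|_{L^2}.
\]
This bounds the eigenvalues of each $\gamma\in S$ and proves (1).

An irreducible representation fixes no point of the ideal boundary of $Y$, so the convex function $\delta$ is proper. Choose $R$ with $\delta>\delta(o)+1$ on the sphere of radius $R$ about $o$. This inequality persists for nearby representations. By convexity, $d(o,y)\le R(1+\delta(y))$ for all of them. Part (2) follows, using the trace inequality for the function $d(u,y)$.
\end{proof}

For an admissible sequence, (A1) and part (2) bound the average distance from $u^\pm(0,\cdot)$ to $o$. Integrating $|\partial_tu|$ along the neck then gives $d(o,go)=O(l)$. Hence $H_j=O(l)$, as claimed in \S\ref{sec:results}.

\subsection{The renormalized energy}\label{sec:renorm}

We subtract the energy of a model map on each end, as is customary for harmonic maps of infinite energy \cite{JZ,Wo}. Fix a point $z$ of a chart and a dominant $\beta$. For a piecewise smooth metric $u$ on $\Sigma$, put
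\[
p^\pm=\pi_\pm(u^\pm)-\theta\lambda,\qquad m^\pm(t)=\int_0^1p^\pm(t,\theta)\,d\theta .
\]
The functions $p^\pm$ are periodic in $\theta$. Define the {\bf excess} by
\[
\varepsilon^\pm=\big(|du^\pm|^2-|d\pi_\pm(u^\pm)|^2\big)+|\partial_tp^\pm\mp\beta|^2+|\partial_\theta p^\pm|^2\ge0 .
\]
Expanding the squares gives, on each end,
\begin{equation}\label{eq:excess}
\int_{t\le\tau}|du^\pm|^2=\int_{t\le\tau}\varepsilon^\pm+\tau(|\lambda|^2-|\beta|^2)\pm2\ip{\beta,m^\pm(\tau)-m^\pm(0)}.
\end{equation}
So the following two expressions agree:
\begin{align}
F_\tau(u)&=\int_{\Sigma_0}|du|^2+\sum_e\Big(2\ip{\beta,m^-(0)-m^+(0)}+\int_{t\le\tau}(\varepsilon^++\varepsilon^-)\Big)\label{eq:F1}\\
&=\int_{\Sigma_\tau}|du|^2+\sum_e\Big(2\tau(|\beta|^2-|\lambda|^2)+2\ip{\beta,m^-(\tau)-m^+(\tau)}\Big).\label{eq:F2}
\end{align}
The first shows that $F_\tau(u)$ increases with $\tau$. We define
\[
F(u)=\lim_{\tau\to\infty}F_\tau(u),\qquad \E_\beta(z)=\inf_uF(u).
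\]
A holomorphic change of adapted frames changes $\E_\beta$ by a pluriharmonic function.

\begin{lemma}\label{lem:tame}
A smooth minimizer $u$ of $F$ with $F(u)<\infty$ is the tame harmonic metric determined by $z$ and $\beta$.
\end{lemma}

\begin{proof}
By \eqref{eq:F2}, $u$ minimizes the energy under compactly supported variations, so it is harmonic. Its excess is integrable, so its energy on cylinders of unit length is bounded. The interior gradient estimate for harmonic maps to $Y$ \cite{ES} then bounds $|du|$. Thus $u$ is tame.

By \eqref{eq:iwasawa}, the flow $\nu e^po\mapsto\nu e^{p+t\beta}o$, with $\nu\in U_+$, does not increase distances for $t\ge0$. Its generator $V$ satisfies $|\partial_tu^+-V|^2\le\varepsilon^+$. By Cauchy--Schwarz and the bound on $|du|$, we get $d(u^+(t,\theta),e^{t\beta}o)=O(\sqrt t)$ for $\theta\in[0,1]$. The $-$ end is similar. Hence flat sections have the required growth rates.
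\end{proof}

\subsection{The upper bound}

For the rest of this section we work under the hypotheses of Theorem \ref{thm:energy}, and put
\[
R_j=\E(\Gamma_j(z_j,h_j))-\sum_e\big(l|\lambda_j|^2+|H_j|^2/l\big).
\]

\begin{lemma}\label{lem:upper}
We have $\limsup R_j\le\E_\beta(z)<\infty$.
\end{lemma}

\begin{proof}
We first describe a way to extend a metric from $\Sigma_\tau$ along an end. On the $+$ end, write $u^+(\tau,\theta)=\nu(\theta)e^{\theta\lambda+p(\theta)}o$ with $\nu(\theta)\in U_+$, and let $m$ be the mean of $p$. Let $\varrho\in\fa$ be dominant with consecutive entries differing by $1$. Given $0<\delta\le1$ and $k\ge1$, define for $s\ge0$
\begin{equation}\label{eq:extend}
u^+(\tau+s,\theta)=\nu(\theta)\exp\big(\theta\lambda+m+(1-s)_+(p(\theta)-m)+s\beta+\sigma(s)\varrho\big)o,
\end{equation}
where $\sigma(s)=k\log(1+\delta s)$. This is equivariant, because $\nu(\theta+1)=A^+\nu(\theta)a^{-1}$. On the $-$ end, use $U_-$, $-\beta$ and $-\varrho$.

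By \eqref{eq:iwasawa}, the unipotent part of $|\partial_\theta u|$ decays at least like $(1+\delta s)^{-k}$. So the extension has integrable excess, and $\E_\beta(z)<\infty$. If the integral of the excess over the circle $t=\tau$ is at most $2\delta^2$, then $|p-m|\le2\delta$ and the excess of the extension is at most
\begin{equation}\label{eq:cost}
C\delta^2+C\int_0^\infty\big(\sigma'(s)^2+\delta^2(1+\delta s)^{-2k}\big)\,ds\le C_k\delta .
\end{equation}

Now fix $u$ with $F(u)<\infty$, and fix $\delta$. Choose $\tau$ so that the excess on each circle $t=\tau$ has integral at most $\delta^2$. Use the same Hermitian metric on $\Sigma_\tau$ for the connection $D_{z_j}$, and compute the excess with $\lambda_j$ and $\beta_j$. This changes $F_\tau$ and the circle integrals by $o(1)$. Extend the metric by \eqref{eq:extend} up to $s=L:=l^{1/4}$.

The map $\tilde\nu=(\nu^+)^{-1}\nu$ satisfies $\tilde\nu(\theta+1)=a\tilde\nu(\theta)a^{-1}$. Both $\tilde\nu$ and $\log\tilde\nu$ are $O(l^C)$ in $C^1[0,1]$, with an exponent depending only on $n$. For $L\le s\le L+1$, keep $\sigma$ constant and replace $\nu$ by $\nu^+\exp((L+1-s)\log\tilde\nu)$. This preserves equivariance. By \eqref{eq:iwasawa}, its excess is $O(l^{C'}(\delta L)^{-2k})$. This is $o(1)$ for a suitable $k$ depending only on $n$. Do the same on the $-$ end.

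At $t_1=\tau+L+1$, the two maps have become $\nu^\pm e^{\theta\lambda_j+q^\pm}o$ with $q^\pm\in\fa$ and $q^\pm=O(L)$. The gluing matrix sends the second map to $\nu^+e^{\theta\lambda_j+q^-+H_j}o$. Interpolate linearly in $\fa$ over the remaining length $l'=l-2t_1$. The integral of $\varepsilon^+$ over this region is
\[
\frac{|H_j+q^--q^+-l'\beta_j|^2}{l'}=\frac{|H_j-l\beta_j|^2}{l}+o(1).
\]
Apply \eqref{eq:excess} to the $+$ end up to $l-t_1$ and to the $-$ end up to $t_1$. The terms containing $q^-$ cancel, and the energy of the neck equals its total excess plus
\[
l(|\lambda_j|^2-|\beta_j|^2)+2\ip{\beta_j,H_j}+2\ip{\beta_j,m^-(0)-m^+(0)}.
\]
We have $|H_j-l\beta_j|^2/l-l|\beta_j|^2+2\ip{\beta_j,H_j}=|H_j|^2/l$. Since the harmonic metric minimizes the energy, \eqref{eq:F1} and \eqref{eq:cost} give $\limsup R_j\le F(u)+C\delta$. Let $\delta\to0$ and take the infimum over $u$.
\end{proof}

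\subsection{The lower bound}

\begin{lemma}\label{lem:distance}
Uniformly for $y^\pm$ in a bounded subset of $Y$, the gluing matrices satisfy
\[
d(y^+,gy^-)^2=|H|^2+2\ip{H,\pi_-(y^-)-\pi_+(y^+)}+o(l).
\]
\end{lemma}

\begin{proof}
Write $y^\pm=b^\pm o$ with $b^\pm\in B_\pm$ bounded. Then
\[
g':=(b^+)^{-1}gb^-=\mu^+h'\mu^-,
\]
where $\mu^\pm\in U_\pm$ and their inverses are $O(l^C)$, and $h'\in T$ satisfies
\[
H':=\log|h'|=H+\pi_-(y^-)-\pi_+(y^+).
\]
It suffices to show that $|\kappa(g')|^2=|H'|^2+o(l)$.

Let $H''$ be the decreasing rearrangement of $H'$, and let $\delta_k=\sum_{i\le k}(\kappa(g')_i-H''_i)$. The sum $\sum_{i\le k}\kappa(g')_i$ is the logarithm of the operator norm of $\Lambda^kg'$, so $\delta_k=O(\log l)$. Summation by parts gives
\[
|\kappa(g')|^2-|H'|^2=2\sum_{k<n}(H''_k-H''_{k+1})\delta_k+O(\log^2l).
\]
The terms with $H''_k-H''_{k+1}\le l^{3/4}$ are $o(l)$.

Suppose that $H''_k-H''_{k+1}>l^{3/4}$. Since $H'$ is within $O(\sqrt l)$ of a dominant vector, its $k$ largest entries are its first $k$. Hence
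\[
\Lambda^kh'=h'_1\cdots h'_k\,\big(P+O(e^{-l^{3/4}})\big),
\]
where $P$ is the orthogonal projection onto the wedge of the first $k$ basis vectors. By triangularity, $(\Lambda^k\mu^+)P(\Lambda^k\mu^-)=P$. So $\delta_k=O(l^Ce^{-l^{3/4}})$, and this term is $o(l)$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
Let $u_j$ be the harmonic metric on $X_j$, and fix $\tau$. Since $\pi_+$ is $1$-Lipschitz, the image of each circle of the neck has length at least $|\lambda_j|$. By Cauchy--Schwarz, the energy of $u_j$ on $[\tau,l-\tau]\times\R/\Z$ is at least
\begin{equation}\label{eq:middle}
(l-2\tau)|\lambda_j|^2+\frac1{l-2\tau}\int_0^1d\big(u_j^+(\tau,\theta),g\,u_j^-(\tau,\theta)\big)^2\,d\theta .
\end{equation}
Put $d_0=d(o,go)$. By Lemma \ref{lem:distance}, $d_0^2=|H_j|^2+o(l)$, and in particular $d_0=O(l)$. For arbitrary $y^\pm$, the triangle inequality gives
\[
d(y^+,gy^-)^2\ge d_0^2-2d_0\big(d(o,y^+)+d(o,y^-)\big).
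\]
Insert this in \eqref{eq:middle} and use Lemma \ref{lem:coercive}(2). We obtain
\[
\|du_j\|^2_{L^2(\Sigma_\tau)}\le R_j+C_\tau\big(1+\|du_j\|_{L^2(\Sigma_\tau)}\big).
\]
By Lemma \ref{lem:upper}, the energy on each $\Sigma_\tau$ is therefore bounded. Lemma \ref{lem:coercive}(2) and interior estimates show that every subsequence of $u_j$ has a further subsequence converging smoothly on compact sets to a metric $u_\infty$.

Along this subsequence the boundary values in \eqref{eq:middle} are bounded. By Lemma \ref{lem:distance}, the expression \eqref{eq:middle} equals
\[
l|\lambda_j|^2+\frac{|H_j|^2}{l}+2\tau(|\beta|^2-|\lambda|^2)+2\ip{\beta,m^-(\tau)-m^+(\tau)}+o(1),
\]
where $m^\pm$ refer to $u_\infty$. By \eqref{eq:F2}, $\liminf R_j\ge F_\tau(u_\infty)$. Letting $\tau\to\infty$, we get
\[
\E_\beta(z)\le F(u_\infty)\le\liminf R_j\le\limsup R_j\le\E_\beta(z).
\]
So $R_j\to\E_\beta(z)$, and Lemma \ref{lem:tame} identifies $u_\infty$. Neither limit depends on the subsequence.
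\end{proof}

\section{Smooth convergence}\label{sec:smooth}

\subsection{Convergence of the potentials}

\begin{lemma}\label{lem:semiconcave}
The restriction of $\E_\beta$ to $N(a)$ is locally semiconcave.
\end{lemma}

\begin{proof}
Regular matrices with the same characteristic polynomial are conjugate, locally holomorphically in parameters. So near a point of $N(a)$ we can choose the connections $D_\zeta$ and the adapted frames to be independent of $\zeta$ on the ends. This changes $\E_\beta$ only by a pluriharmonic function. For a fixed Hermitian metric $u$, the only term of \eqref{eq:F1} that depends on $\zeta$ is then the integral over $\Sigma_0$. In particular, $\E_\beta$ is locally bounded above.

By the proof of Theorem \ref{thm:energy}, a smooth minimizer $u_\zeta$ exists for every $\zeta$. The bound $F_1(u_\zeta)\le C$, together with \eqref{eq:F2} and Lemma \ref{lem:coercive}(2), bounds its energy on $\Sigma_1$. Hence the $u_\zeta$ are locally uniformly bounded in $C^1(\Sigma_0)$. Thus $\E_\beta$ is locally an infimum of functions that are uniformly bounded in $C^2$.
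\end{proof}

\begin{proposition}\label{prop:limit}
The function $\E_\beta$ is a smooth local K\"ahler potential for a hyperk\"ahler metric $g_N$ on $N$. The pullbacks of Hitchin's metrics by $\Theta_j$ converge smoothly to $g_N+|d\xi|^2+|d\eta|^2$.
\end{proposition}

\begin{proof}
In the coordinates \eqref{eq:chart}, the sum $\sum_e(l|\lambda|^2+|H|^2/l)$ equals $|\re\xi|^2+|\re\eta|^2$ plus a real affine function. Subtract this affine function from $\Theta_j^*\E$ and call the result $\varphi_j$. By (H2), $\varphi_j$ is a K\"ahler potential for the pulled-back metric. Theorem \ref{thm:energy} applies along every convergent sequence of points, so
\[
\varphi_j\longrightarrow\E_\beta(\zeta)+|\re\xi|^2+|\re\eta|^2
\]
locally uniformly.

By (H1), $\det(\partial\bar\partial\varphi_j)=|f_j|^2$, where $f_j$ is a fixed multiple of the coefficient of the top power of $\Theta_j^*\Omega$. We compute it with Lemma \ref{lem:glue}(2). Since $d\log a=d\xi/\sqrt l$ and $d\log h=\sqrt l\,d\eta$, the powers of $l$ cancel at each node. So $f_j$ converges to a nonzero multiple of the coefficient of the top power of $\Omega_N$. Proposition \ref{prop:savin} and Lemma \ref{lem:semiconcave} now give smoothness and smooth convergence.

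The forms $\Theta_j^*\Omega$ are parallel and have constant norm. A subsequence therefore converges to a parallel form $\Omega_\infty$ that makes the product metric hyperk\"ahler. By Lemma \ref{lem:glue}(2), $\Omega_\infty$ restricts to $\Omega_N$ on $N$, and its contractions with the $\eta$-directions are the components of $\pm d\xi$. So the flat factor is the quaternionic span of the $\eta$-directions. Its orthogonal complement $TN$ is then quaternionic too, and $g_N$ is hyperk\"ahler.
\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
It remains to show that $g_N=g_\beta$. Let $v$ be tangent to $N$ at $z$, and extend it as a constant vector in the coordinates $\zeta$. Let $\alpha=\partial_vD_z-D_zs$ be a compactly supported representative of $v$. Since $\Ad_{A^\pm}-1$ has constant rank, the equation $D_{z'}s_{z'}=\partial_vD_{z'}$ can be solved far out on the ends, continuously in $z'$ and with $s_z=s$. So $\alpha$ extends to a continuous family $\alpha_{z'}$ of closed forms supported in a fixed compact set.

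Fix $(\xi,\eta)$, and let $z_j\to z$ be the corresponding points in \eqref{eq:chart}. The form $\alpha_j=\alpha_{z_j}$ defines a tangent vector to $M_j$. It leaves the ends and their gluing untouched. By Lemma \ref{lem:glue}(3), it changes $\log h$ only through the induced change of adapted frames. The rate of that change is continuous in $z'$, and hence bounded. So the tangent vector has components $(v,0,O(l^{-1/2}))$, and its squared norm tends to $g_N(v,v)$. By (H1), this squared norm is at most $\|\alpha_j\|^2$, which tends to $\|\alpha\|^2$ by Theorem \ref{thm:energy}. Hence $g_N\le g_\beta$.

For the converse, let $\alpha_j+Ds_j$ be the harmonic representative on $X_j$, so that $\|Ds_j\|\le\|\alpha_j\|$. Integration by parts and $\nabla^*\psi=0$ give
\[
\|Ds_j\|^2=\|\nabla s_j\|^2+\|[\psi,s_j]\|^2\ge\big\|d|s_j|\big\|^2 .
\]
By irreducibility, $s_j$ is bounded in $W^{1,2}(\Sigma_\tau)$ for each $\tau$. A weak limit $s_\infty$ satisfies
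\[
\|\alpha+Ds_\infty\|^2\le g_N(v,v),\qquad d|s_\infty|\in L^2(\Sigma).
\]
By Hardy's inequality, $|s_\infty|/(1+t)$ is square integrable on the ends. Let $\chi$ be a compactly supported cutoff equal to $1$ near $0$. Then $\alpha+D(\chi(t/\tau)s_\infty)$ converges in $L^2$ to $\alpha+Ds_\infty$ as $\tau\to\infty$. After smoothing, these forms are competitors in \eqref{eq:L2}. Hence $g_\beta\le g_N$.
\end{proof}

\section{Gromov--Hausdorff convergence}\label{sec:GH}

\subsection{A criterion}

\begin{lemma}\label{lem:GH}
Let $(M_j,p_j)$ be complete connected manifolds of fixed dimension with $\mathrm{Ric}\ge0$. Let $Q$ be a connected Riemannian manifold. Let $\Pi_j$ be proper submersions from open subsets of $M_j$ onto open sets exhausting $Q$, with $\Pi_j(p_j)\to q_0\in Q$. Assume that, uniformly over compact subsets of $Q$:
\begin{itemize}
\item[(a)] the fibres are connected and their diameters tend to $0$;
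\item[(b)] $d\Pi_j$ is $(1+o(1))$-bi-Lipschitz on horizontal vectors;
\item[(c)] the fibres have volume $(1+o(1))c_j$ for some constants $c_j$.
\end{itemize}
Then every ball of fixed radius at bounded distance from $p_j$ has volume comparable to $c_j$. Assume moreover:
\begin{itemize}
\item[(d)] for all $R,\delta>0$ and compact $S\subset Q$, there is a locally Lipschitz function $\chi:Q\to[0,1]$, equal to $1$ on $S$, such that $\supp\chi\cap\overline B_R(q_0)$ is compact and $\int_{B_R(q_0)}|d\chi|\le\delta$.
\end{itemize}
Then $(M_j,p_j)$ converges to the metric completion of $(Q,q_0)$.
\end{lemma}

\begin{proof}
A small ball about $p_j$ lies over a compact subset of $Q$ and contains the preimage of a fixed neighbourhood of $q_0$. So its volume is comparable to $c_j$. The first assertion follows by Bishop--Gromov comparison.

Let $y_j$ and $y_j'$ lie over $q$ and $q'$. Lifting paths horizontally shows that
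\begin{equation}\label{eq:upperdist}
\limsup d(y_j,y_j')\le d_Q(q,q'),
\end{equation}
uniformly for $q,q'$ in compact sets.

Fix $q$, $y_j$, $R$ and a small $r>0$. We claim that there is a compact set $S'\subset Q$ with the following property. For large $j$ and every $y\in B_R(y_j)$, there is a point
\begin{equation}\label{eq:claim}
y'\in B_r(y)\cap\Pi_j^{-1}(S')\qquad\text{with}\qquad d_Q(q,\Pi_j(y'))\le d(y_j,y)+5r .
\end{equation}
Put $\phi=(R+1-d_Q(q,\cdot))_+$. By (d), choose $\chi$ equal to $1$ on $B_{2r}(q)$ such that $S'=\supp(\chi\phi)$ is compact and $\int_{S'}|d\chi|\le\delta$. Extend $\phi_j=(\chi\phi)\circ\Pi_j$ by zero to $M_j$. By (b) and (c),
\[
|d\phi_j|\le1+o(1)+k_j,\qquad k_j\ge0,\qquad\int_{M_j}k_j\le2(R+1)\delta c_j .
\]
Apply \eqref{eq:segment} to $k_j$ and the balls $B_r(y_j)$ and $B_r(y)$, whose volumes are comparable to $c_j$. If $\delta$ is small enough in terms of $q$, $r$ and $R$, we find $y''\in B_r(y_j)$ and $y'\in B_r(y)$ with
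\[
\phi_j(y'')-\phi_j(y')\le d(y'',y')+r .
\]
Since $\phi_j(y'')\ge R+1-2r$, it follows that $\phi_j(y')\ge R+1-d(y_j,y)-5r>0$. This proves \eqref{eq:claim}.

Taking $y=y_j'$ and letting $r\to0$ shows that $d(y_j,y_j')\to d_Q(q,q')$. The convergence is uniform on compact sets by \eqref{eq:upperdist}. The claim also says that $B_R(y_j)$ lies within distance $r$ of $\Pi_j^{-1}(S')$. Consequently $B_R(q)$ lies within distance $2r$ of $S'$. Together these statements give pointed Gromov--Hausdorff convergence.
\end{proof}

\subsection{Application to the moduli spaces}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The metric $g_\beta$ is hyperk\"ahler by \S\ref{sec:smooth}. Choose a regular function $f$ on $\cX$ which vanishes outside $\cN$ and has $f(x)\ne0$. Put $W_\Psi=\prod_eW_{\Psi_e}$ and
\begin{gather*}
N_f=N\cap\{f\ne0\},\qquad P=\{(\xi,b)\in\ft^I\times\fa^I:\xi_i\ne\xi_k\text{ for }(i,k)\in\Psi'\},\\
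Q=N_f\times P/W_\Psi .
\end{gather*}
The group $W_\Psi$ acts freely on $P$. The sets removed from $N$ and from $\ft^I\times\fa^I$ have real codimension at least two. So $Q$ is connected and its completion is the space in the theorem. We verify the hypotheses of Lemma \ref{lem:GH}.

\emph{The submersions.} By a diagonal argument, it suffices to work over a fixed relatively compact open subset of $Q$. Cover its projection to $N$ by finitely many charts, and fix a smooth retraction $\varpi$ onto $N$ of a neighbourhood of $N$ in $\cN$. A bundle in the image of one of the maps $\Theta_j$, with its ordering of the eigenvalues, determines a point $\varpi\in N$ and vectors $\xi$ and $\re\eta$. The first two do not depend on the chart and are equivariant under reordering by $W_\Psi$.

By Lemma \ref{lem:glue}(3), changing the chart or reordering by $w\in W_\Psi$ replaces $\re\eta$ by $w\re\eta$ plus a pluriharmonic function of $(\zeta,\xi)$ of size $O(l^{-1/2}\log l)$. This function tends to zero in $C^1$. Using a partition of unity on $N$ and averaging over $W_\Psi$, we obtain an equivariant function $b$. In every chart, $b-\re\eta$ depends only on $(\zeta,\xi)$ and tends to zero in $C^1$.

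Suppose that two orderings of one bundle both have bounded $(\xi,b)$. By Lemma \ref{lem:glue}(3), they differ by a permutation that moves $\hat a_j$ and $\hat\beta_j$ by $O(l^{-1/2})$. For large $j$, such a permutation lies in $W_\Psi$. Hence $\Pi_j=(\varpi,[\xi,b])$ is well defined on an open subset of $M_j$.

By Lemma \ref{lem:glue}(1), $\Pi_j$ is a fibre bundle. Its fibre is a finite quotient of the maximal compact subgroup of $T^I$. It is parametrized by $\operatorname{Im}\eta$, with periods of order $l_e^{-1/2}$. Theorem \ref{thm:smooth} gives (a), (b) and (c), with $c_j$ a constant multiple of $\prod_el_e^{-(n-1)/2}$. By (A2), (A3) and the choice of centres, $\Pi_j(\rho_j)$ stays in a compact subset of $Q$. We pass to a subsequence along which it converges.

\emph{The cutoffs.} By \eqref{eq:upperdist} and the first assertion of Lemma \ref{lem:GH}, bounded subsets of $Q$ have finite volume. By (A1), (H3) and Lemma \ref{lem:coercive}(1), every regular function on $\cX$ is bounded on $B_R(\rho_j)$, uniformly in $j$. It is therefore bounded on bounded subsets of $N$. Consequently, a closed bounded subset of $N$ on which $|f|$ is bounded away from zero is compact.

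Regard $f$ as a holomorphic function on $M_j$. For a large constant $C$, the function $U=C-\log|f|$ is superharmonic and at least $1$ on $B_{2R}(\rho_j)$. Test $\Delta U\le0$ against $\phi^2/U$, where $\phi$ is a linear cutoff between $B_R$ and $B_{2R}$. This gives
\[
\int_{B_R(\rho_j)}|d\log U|^2\le4R^{-2}\vol B_{2R}(\rho_j)\le C_Rc_j .
\]
Divide by $c_j$ and pass to the limit over compact subsets of $Q$. We find that $d\log U$ is square integrable, and hence integrable, on $B_{R-1}(q_0)\subset Q$. Put
\[
\chi_1=\min\big(1,(2-\Lambda^{-1}\log U)_+\big).
\]
It vanishes where $|f|$ is small. For large $\Lambda$ it equals $1$ on any given compact set, and $\int_{B_{R-1}(q_0)}|d\chi_1|=O(1/\Lambda)$.

Let $\chi_2$ be a linear cutoff on $P/W_\Psi$ which vanishes within distance $\epsilon$ of the removed subspaces and equals $1$ beyond distance $2\epsilon$. These subspaces have codimension two, and bounded subsets of $N$ have finite volume. So $\int|d\chi_2|=O(\epsilon)$ on bounded subsets of $Q$. The product $\chi_1\chi_2$ verifies (d), and the convergence follows.

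\emph{Realization of the types.} Given $(x,a,\beta,\Psi)$, choose $\xi_1\in\ft^I$ on which exactly the roots of $\Psi$ vanish, and choose $\xi_2\in\ft^I$ with distinct entries. Put
\[
a_j=a\exp(l^{-1/4}\xi_1+l^{-1/2}\xi_2),\qquad h_j=e^{l\beta}.
\]
Since $Z\to T^I$ is a submersion, there are points $z_j\to(x,a)$ over $a_j$. The sequence $\Gamma_j(z_j,h_j)$ satisfies (A2) and (A3). The proof of Theorem \ref{thm:energy} shows that its energy is $O(1)$ on $\Sigma_0$ and $l|\lambda_j|^2+|H_j|^2/l+O(1)$ on each neck. So (A1) holds, and the type is the prescribed one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
By (A1) and Lemma \ref{lem:coercive}(1), a subsequence of the restrictions $\rho_j|_{\Sigma_0}$ converges in $\cX$. Genericity implies (A2) and (A3), and gives $\Psi=\emptyset$. It also implies that $N(a)$ is closed in $\cX$. We showed above that regular functions on $\cX$ are bounded on bounded subsets of $N$. Hence closed bounded subsets of $N$ are compact, and $N$ is complete.
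\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Generic eigenvalues}
Suppose that a bundle has a flat subbundle of rank $0<k<n$ on a component of $\Sigma$. Taking determinants gives a multiplicative relation among $k$ eigenvalues from each end of that component. If the component contains the marked point, the relation includes the factor $e^{2\pi idk/n}\ne1$.

If $\Sigma$ is connected, this factor prevents the relation from holding identically on $T^I$. If $\Sigma$ is disconnected, some node has exactly one end on the given component, with the same effect. So Corollary \ref{cor:generic} applies to all $a$ outside finitely many hypersurfaces.

\subsection{Rank two and pairs of pants}
Let $n=2$, and let a curve of genus $\gamma$ degenerate to one with $3\gamma-3$ nodes. An irreducible $\mathrm{SL}(2,\C)$-bundle on a pair of pants is determined by its three boundary traces, so $N$ is a point. For generic $a$, the manifolds $M_j$, which have real dimension $12\gamma-12$, therefore collapse to the Euclidean space $\R^{9\gamma-9}$.

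\subsection{Unipotent monodromy}
Let the limiting curve be irreducible with one node, and take $a=1$ and $\beta=0$. Then $N(a)$ parametrizes bundles with two regular unipotent local monodromies, so the Higgs fields have nilpotent residues. It is nonempty, because $\Sigma$ has positive genus and every element of $G$ is a commutator. Irreducibility is automatic, since $d$ is coprime to $n$.

Every root subsystem is allowed in Theorem \ref{thm:main}. Hence each partition $n=n_1+\dots+n_s$ gives a limit
\[
\overline N\times(\fa\otimes\R^3)/(S_{n_1}\times\dots\times S_{n_s}).
\]
For $n=2$, the two limits are $\overline N\times\R^3$ and $\overline N\times\R^3/\{\pm1\}$. In particular, the limiting harmonic bundle on the normalization does not by itself determine the limit of the moduli spaces.

\end{document}
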